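\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\title{Boundedness of Albanese varieties of multiple planes and of Mordell--Weil ranks}
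\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Albanese variety of an $n$-fold cover of $\PP^2$ with irreducible branch curve has dimension at most $c(n)m$, where $m$ is the largest multiplicity of a point of that curve. The degree of the curve does not enter and the monodromy group is arbitrary. In particular, the irregularity of smooth, simply branched $n$-fold planes is bounded in terms of $n$ alone. The Mordell--Weil rank of a $g$-dimensional abelian variety over $\CC(x,y)$, isotrivial or not, is shown to be at most $c(g)m$, provided that the variety is geometrically simple or that its curve of bad reduction is irreducible.
\end{abstract}

\maketitle

\section{Introduction}

A branched cover of the projective plane is seldom irregular. For cyclic covers this was observed by Zariski \cite{zariski}. For cyclic covers, and under additional conditions for abelian ones, Libgober showed that the simple factors of the Albanese variety come from the singular points of the branch curve (cf.\ \cite{libcyclic}, \cite{libabelian}, and \cite{acl} for the relation with pencils). These results say which factors can occur. They leave open how many times a factor occurs, a problem pointed out in \cite[Section 4]{libabelian}. It contains the problem of bounding Mordell--Weil ranks of isotrivial abelian varieties over $\CC(x,y)$.

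The bounds known to us grow with the degree of the branch curve. If $f=0$ is a curve of degree $6k$ with nodes and cusps, the rank of $v^2=u^3+f$ is at most $10k-2$ (cf.\ \cite{coglib}). Kloosterman \cite{kloosterman} lowered this to about $5.34k$. The recent bounds of \cite{gmpsw} for general elliptic fibrations are obtained by restriction to curves and depend on the degree of the discriminant on them. For non-abelian covers much less is known. Smooth covers of $\PP^k$ of degree at most $k$ are regular (cf.\ \cite{lazarsfeld}), and triple planes with small invariants have been studied in detail (cf.\ \cite{fpv}, \cite{cilmir}).

In this paper we give bounds which do not involve the degree, for covers with arbitrary monodromy and for abelian varieties with varying moduli. Let $B$ be a reduced plane curve and let $m$ be the largest multiplicity of its points. For a Galois cover branched along $B$ we prove that a primitive representation of dimension $\rho$ occurs in $H^1$ at most $c(\rho)m$ times, whatever the order of the group (Theorem \ref{finite}). If $B$ is irreducible, this holds for all irreducible representations. It follows that an $n$-fold plane $X$ satisfies
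\[
\dim {\rm Alb}(X)\le c(n)\,m
\]
if $B$ is irreducible, or the branching is simple, or the monodromy group is alternating or symmetric and $n\ge5$. For smooth $X$ the bound depends only on $n$ (Corollary \ref{planes}).

The same method applies to an abelian variety $A$ of dimension $g$ over $\CC(x,y)$ with good reduction outside $B$. If $B$ is irreducible or $A$ is geometrically simple, then the Mordell--Weil rank of $A$ is at most $c(g)m$ (Theorem \ref{mw}). This covers every elliptic curve over $\CC(x,y)$. Some hypothesis of this kind is needed: for covers the bound is false without it, and for abelian surfaces it would imply that ranks of elliptic curves over $\CC(t)$ are bounded. We do not describe the excluded cases, and we do not compute the constants.

The proof has two parts. First, abelian integrals, or logarithms of sections of $A$, are multivalued sections of a very negative vector bundle. We show that if there are many of them, they satisfy a system of linear differential equations whose symbol has small degree. Then $B$ is a union of leaves of a web of small degree. Second, the leaves cross many times, and at the crossings the local monodromies act independently of each other. We show that this contradicts Bogomolov's inequality.

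Several ideas come from elsewhere. The comparison of degrees of spaces of derivatives is modelled on Wronskian arguments in transcendence theory (cf.\ \cite{chud}) and on extactic divisors (cf.\ \cite{flp}). The stabilization of symbols is that of Macaulay and of Cartan and Kuranishi. Proposition \ref{web} is a variant of the Poincar\'e problem (cf.\ \cite{cln}). Lemma \ref{bg} is a limiting form of Mochizuki's inequality for filtered local systems \cite[Cor.~6.8]{mochizuki}, and we prove it directly.

Section \ref{prelim} fixes notation and introduces the primitivity condition. Section \ref{equations} constructs the differential equations, and Section \ref{webs} studies curves invariant under a web. The main theorem, on local systems, is proved in Section \ref{main}. Section \ref{covers} deals with multiple planes and the last section with Mordell--Weil ranks. All varieties are defined over $\CC$.

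\section{Preliminaries}\label{prelim}

\subsection{Local systems}

Throughout, $B\subset\PP^2$ is a reduced curve of degree $d$ whose points have multiplicity at most $m$, and $U=\PP^2\setminus B$. A local system $V$ on $U$ is \emph{ramified} along a component of $B$ if the meridians of that component act non-trivially.

\begin{dfn}\label{primitive}
An irreducible local system $V$ on $U$ is \emph{primitive along $B$} if the following holds for every normal subgroup $\Pi\subset\pi_1(U)$ of finite index. A meridian which lies in $\Pi$ and acts non-trivially on $V$ acts non-trivially on every non-zero $\Pi$-invariant subspace of $V$.
\end{dfn}

This property is preserved by automorphisms of $\CC$ and by deleting unramified components of $B$. It holds in each of the following cases.
\begin{enumerate}
\item[(a)] $V$ is not induced from a proper subgroup of finite index, e.g.\ $\rk V=1$. Then $V|_\Pi$ is isotypic by Clifford's theorem.
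\item[(b)] The normal closure of each meridian acts on $V$ either trivially or irreducibly.
\item[(c)] $B$ is irreducible. This is a case of (b), since $\pi_1(U)$ is generated by meridians.
\end{enumerate}

Let $P'\subset\PP^2$ be the complement of a finite set containing the singular points of $B$, and let $j:U\cap P'\to P'$ be the inclusion. Denote by $\cV$ Deligne's extension of $V\otimes\cO$ to $P'$ for which the eigenvalues of the residues have real parts in $[0,1)$ (cf.\ \cite{deligne70}). It is an algebraic bundle, its analytic sheaf contains $j_*V$, and $-d\rk V<\deg\cV\le0$. We extend bundles on $P'$ to reflexive sheaves on $\PP^2$. For an algebraic quotient bundle $\cQ$ of $\cV$ put
\begin{equation}\label{defW}
W(V,\cQ)=\ker\bigl(H^1(P',j_*V)\to H^1(P',\cQ^{an})\bigr).
\end{equation}
This space embeds in $H^1(U,V)$. The latter embeds in the cohomology of a general line, so
\begin{equation}\label{trivial}
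\dim W(V,\cQ)\le d\rk V .
\end{equation}

\subsection{Slopes}

We shall use the following standard fact twice.

\begin{lemma}\label{gap}
Let $\cG$ be a torsion free sheaf on a smooth projective surface with an ample divisor $H$. Let $\nabla:\cG\to\cG\otimes\Omega^1(D)$ be a connection which is irreducible at the generic point. If $\Omega^1(D)$ embeds in a sum of copies of $\cO(D')$, then consecutive Harder--Narasimhan slopes of $\cG$ differ by at most $D'\cdot H$.
\end{lemma}

\begin{proof}
A proper step $\cG_i$ of the filtration is not preserved by $\nabla$. So there is a non-zero $\cO$-linear map $\cG_i\to(\cG/\cG_i)(D')$.
\end{proof}

If $V$ is irreducible of rank $\rho$, it follows that all subsheaves of $\cV^\vee$ have slope at most $\rho d$.

\subsection{Characteristic varieties of $\cD$-modules}

Let $\cD$ be the sheaf of algebraic differential operators on $\PP^2$ and $\cD_k$ the subsheaf of operators of order at most $k$. The characteristic variety $\Ch\cM\subset T^*\PP^2$ of a coherent $\cD$-module should not be confused with the varieties of characters used in \cite{libabelian}. We need three facts.

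First, if $\Ch\cM\ne T^*\PP^2$, then $\cM$ has a holonomic submodule $\cN$ such that all components of $\Ch(\cM/\cN)$ have dimension $3$ (cf.\ \cite[Thm.~2.3.3]{htt}).

Second, if $V$ is irreducible, every non-zero coherent submodule of $\cV(*B)$ contains the minimal extension of $V$ (cf.\ \cite[Thm.~3.4.2]{htt}).

Third, the characteristic variety of the minimal extension is the microsupport of the intersection complex $IC(V)$ (cf.\ \cite[Thm.~11.3.3]{ks}). We denote it by $\Ch V$. By duality $\Ch V=\Ch V^\vee$. It contains the zero section and the conormal varieties of the ramified components of $B$.

In affine coordinates $x,y$ we write $\xi,\eta$ for the symbols of $\partial_x,\partial_y$.

\section{Differential equations of small degree}\label{equations}

The result of this section needs neither primitivity nor any assumption on the singularities of $B$.

\begin{theorem}\label{pde}
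For $\rho\ge1$ and $\varepsilon>0$ there are constants $r_0,c$ with the following property. Let $V$ be an irreducible local system of rank $\rho$ on $U$, and let $\cQ$ be a quotient bundle of $\cV$ with $\deg\cQ\le-\varepsilon d$. Assume that $r=\dim W(V,\cQ)\ge r_0$. Then, in suitable affine coordinates, $\Ch V$ is contained over $\CC^2$ in the zero set of a square free polynomial
\begin{equation}\label{sigma}
\sigma=\sum_{i=0}^s a_i(x,y)\,\xi^{s-i}\eta^i,\qquad a_0\neq0,
\end{equation}
with $1\le s\le c$ and $\deg a_i\le cd/r$.
\end{theorem}

\begin{proof}
All constants in this proof depend only on $\rho$ and $\varepsilon$. Put $W=W(V,\cQ)$ and $K=\CC(x,y)$.

\smallskip
\emph{Step 1. The universal extension.}
The inclusion $W\subset H^1(P',j_*V)$ defines a locally split extension of the constant sheaf $W$ by $j_*V$. Pushing it out along $j_*V\to\cV$ we get an exact sequence of logarithmic connections
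\[
0\to\cV\to\cE\to W\otimes\cO\to0 ,
\]
which splits locally on $P'$ in the classical topology. The bundle $\cE$ is a Deligne extension, hence algebraic. By (\ref{defW}) the map $\cV\to\cQ$ extends to a holomorphic map $\cE\to\cQ$. This map is algebraic by Hartogs' theorem and GAGA. Dually, in
\[
0\to W^\vee\otimes\cO\to\cE^\vee\to\cV^\vee\to0
\]
the subsheaf $\cQ^\vee\subset\cV^\vee$ lifts to $\cE^\vee$. Let $\cF\subset\cE^\vee$ be the lift of its maximal destabilizing subsheaf. Then $\cF$ is semistable of slope at least $\varepsilon d/\rho$.

The generic fibre $M$ of $\cE^\vee$ is a module over $\cD_K=K\langle\partial_x,\partial_y\rangle$ of dimension $r+\rho$ over $K$. We claim that
\begin{equation}\label{proper}
\text{every proper $\cD_K$-submodule of $M$ lies in $W^\vee\otimes K$.}
\end{equation}
Indeed, a submodule corresponds to a local subsystem on $U$. If it does not lie in $W^\vee\otimes K$, it maps onto $V^\vee$. Its annihilator then splits the extension over a subspace of $W$. This subspace is zero because $W$ embeds in $H^1(U,V)$. In particular, $\cF$ generates $M$.

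\smallskip
\emph{Step 2. Linear growth.}
Let $\cL_k=\cD_k\cF$, a coherent subsheaf of the constant sheaf $M$ on $\PP^2$, and let $M_k$ be its generic fibre. Because of the local splitting, $\cL_k$ lies locally on $P'$ in $(W^\vee\otimes\cO)\oplus\cV^\vee(kB)$. So $\cL_k$ is an extension of a subsheaf of $\cV^\vee(kB)$ by a subsheaf of a trivial bundle. By Lemma \ref{gap},
\begin{equation}\label{upper}
\deg\cL_k\le\rho(k+\rho)d .
\end{equation}

On the other hand, $\cL_k/\cL_{k-1}$ is a quotient of $\Sym^kT_{\PP^2}\otimes\cF$, hence of a sum of copies of $\cF$. If $s_k$ is its rank, its degree is therefore at least $s_k\varepsilon d/\rho$. With $a=\rho^2/\varepsilon$ we obtain
\begin{equation}\label{linear}
\dim M_k=s_0+\dots+s_k\le a(k+\rho).
\end{equation}

\smallskip
\emph{Step 3. A long interval on which $s_k$ is constant.}
By (\ref{linear}) there is a bounded $k_0\ge1$ with $s_{k_0}\le k_0$. The graded $K[\xi,\eta]$-module $\gr M$ is generated by $M_0$. Suppose that $\gr_kM\ne(\eta-t\xi)\gr_{k-1}M$ for some $t\in\CC$. Then $\gr_kM$ has a non-zero linear functional of the form $p\otimes f\mapsto p(1,t)\varphi_t(f)$, where $p$ is a form of degree $k$ and $f\in M_0$. Such functionals for $k+1$ distinct values of $t$ are linearly independent. Taking $k=k_0$, we see that after a general linear change of coordinates
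\begin{equation}\label{onto}
\gr_kM=\eta\,\gr_{k-1}M\qquad\text{for all }k\ge k_0 .
\end{equation}
So $s_k$ does not increase for $k\ge k_0$.

Put $L=\lfloor r/a\rfloor-\rho$. For $k\le L$ we have $\dim M_k\le r<\dim M$, and hence $s_k\ge1$. Thus $s_k$ takes at most $k_0$ values on $[k_0,L]$. If $r_0$ is large, there is an interval $[k_1,k_2]\subset[k_0,L]$ with
\begin{equation}\label{long}
k_2-k_1\ge c_1r,\qquad c_1>0,
\end{equation}
on which $s_k$ has a constant value $s_*$, where $1\le s_*\le k_0$.

\smallskip
\emph{Step 4. Prolongation.}
We construct a $\cD_K$-module which agrees with $M$ up to order $k_2$ and continues to grow at the same rate. Let $R=K\langle\partial_y\rangle$ and
\[
M^\sharp=(R\otimes_KM_{k_1})\big/\,R\cdot\{\partial_y\otimes u-1\otimes\partial_yu:\ u\in M_{k_1-1}\}.
\]
If $b_1,\dots,b_{s_*}\in M_{k_1}$ lift a basis of $\gr_{k_1}M$, then division by the relations gives
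\begin{equation}\label{free}
M^\sharp=M_{k_1-1}\oplus\bigoplus_iRb_i
\end{equation}
as vector spaces, and the $R$-module $\bigoplus Rb_i$ is free. Multiplication by $\eta$ is a bijection $\gr_{k_1}M\to\gr_{k_1+1}M$. Therefore the natural map $M^\sharp\to M$ identifies $M_{k_1}+\partial_yM_{k_1}\subset M^\sharp$ with $M_{k_1+1}$. Using this identification, define
\[
\partial_x(P\otimes u)=P_x\otimes u+P\cdot\partial_xu\qquad(P\in R,\ u\in M_{k_1}),
\]
where $P_x$ is obtained by differentiating the coefficients of $P$. This is well defined on the tensor product and commutes with $\partial_y$. It annihilates the relations, because $\partial_x\partial_yu=\partial_y\partial_xu$ in $M_{k_1+1}$ for $u\in M_{k_1-1}$. So $M^\sharp$ is a $\cD_K$-module, it is generated by $M_0$, and it maps onto $M$. Its graded pieces have dimension $s_*$ in all degrees $k\ge k_1$.

Let $\cM=\cD\cF\subset M^\sharp$, with the good filtration $\cM_k=\cD_k\cF$. For $k\le k_2$ the surjection $\cM_k\to\cL_k$ is an isomorphism, since both sheaves are torsion free of the same rank. Over a general point of $\PP^2$ the variety $\Ch\cM$ consists of at most $s_*$ lines. Let $\sigma$ be a reduced equation, over $\CC^2$, of the union of its three-dimensional components. It has the form (\ref{sigma}) with $s\le s_*$.

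\smallskip
\emph{Step 5. The degree of $\sigma$.}
Make one more general linear change of coordinates. Then $a_0$ is non-zero and square free, and its degree $e_0$ is the maximum of the degrees of the $a_i$. The argument for (\ref{onto}) applies to $M^\sharp$. So $\eta:\gr_kM^\sharp\to\gr_{k+1}M^\sharp$ is bijective for $k\ge k_1$.

The vector field $\partial_y$ is regular on $\PP^2$, so $\eta$ acts on $\gr\cM$. Let $\cG$ be the quotient of $\gr\cM$ by the subsheaf of elements killed by a power of $\eta$. For $k\ge k_1$ the sheaf $\cG_k$ has rank $s_*$, and so $\deg\gr_k\cM\ge\deg\cG_k\ge0$.

Since $\eta$ does not divide $\sigma$, the support of $\cG$ contains $\{\sigma=0\}$. If $a_0(p)=0$, the support of $\cG/\eta\cG$ therefore contains the line $\eta=0$ in $T^*_p\PP^2$. As $\cG$ is generated in degree $0$, every graded piece of $\cG/\eta\cG$ is non-zero at $p$. For $k>k_1$ the injection $\eta:\cG_{k-1}\to\cG_k$ thus has a torsion cokernel whose support contains the curve $a_0=0$. Hence $\deg\cG_k\ge\deg\cG_{k-1}+e_0$. Summing and using (\ref{upper}), we get
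\[
\tfrac12(k_2-k_1)^2e_0\le\deg\cL_{k_2}\le\rho rd/a .
\]
By (\ref{long}), $e_0\le cd/r$.

\smallskip
\emph{Step 6. Removal of the holonomic part.}
Let $\cN\subset\cM$ be a holonomic submodule such that $\Ch(\cM/\cN)$ has pure dimension $3$. Then $\sigma$ vanishes on $\Ch(\cM/\cN)$. The generic fibre of $\cN$ has finite dimension, so it meets the free module $\bigoplus Rb_i$ trivially. By (\ref{free}) its dimension is at most $\dim M_{k_1-1}<\dim M$. By (\ref{proper}) its image in $M$ lies in $W^\vee\otimes K$.

Thus the non-zero map $\cM\to\cV^\vee(*B)$ factors through $\cM/\cN$. Its image contains the minimal extension of $V^\vee$, and so $\Ch V\subset\Ch(\cM/\cN)$. Finally $s\ge1$, since $\Ch V$ contains the zero section.
\end{proof}

\section{Curves invariant under a web}\label{webs}

Let $\sigma$ be a square free polynomial (\ref{sigma}) with $s\ge1$ and $\deg a_i\le e_0$, and put $e=2s(e_0+1)$. Let $\Delta$ be the reduced union of the line at infinity, the curve $a_0=0$ and the discriminant curve of the binary form $\sigma$. Then $\deg\Delta\le e$. Outside $\Delta$ the equation $\sigma=0$ defines, locally, $s$ regular and pairwise transversal foliations. Call a curve \emph{invariant} if $\sigma$ vanishes on its conormal variety. Outside $\Delta$ an invariant curve has only ordinary multiple points. We show that, when $d$ is large compared with $me$, these points account for almost all of its self-intersection.

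\begin{prop}\label{web}
Let $B$ be an invariant curve having no component in $\Delta$. There are a smooth projective surface $Z$ and a morphism $\pi:Z\to\PP^2$, which is an \'etale Galois cover of degree $N\le s!$ over $\PP^2\setminus\Delta$, with the following properties. Let $F=\pi^{-1}(\Delta)_{red}$, and let $C$ be the closure of $\pi^{-1}(B\setminus\Delta)$. Then $C=C_1+\dots+C_s$, where the $C_i$ are smooth, possibly disconnected or empty, and have no common components. Every point of $C\cap F$ is a node of $C+F$. Moreover
\begin{equation}\label{crossings}
\sum_{i\ne j}C_i\cdot C_j\ge Nd^2-O(mde),\qquad
\sum_{\Gamma}\max(0,-\Gamma^2)=O(mde),
\end{equation}
where $\Gamma$ runs through the components of $C$ and the implied constants depend only on $s$.
\end{prop}

We begin with a local statement.

\begin{lemma}\label{order}
Let $f=0$ be a reduced curve germ in $(\CC^2,0)$ of multiplicity at most $\mu$. Let $\omega$ be a holomorphic $1$-form whose restriction to each branch is zero. Let $\phi$ be a germ of a holomorphic map from a manifold to $(\CC^2,0)$, and let $t$ be a coordinate on the manifold. If $t^n$ divides $\phi^*f$, then $\phi^*\omega\in t^{\lceil n/\mu\rceil}\,\Omega^1(\log t)$.
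\end{lemma}

\begin{proof}
In suitable coordinates $f$ is a unit times a product of at most $\mu$ factors $y-y_i(x)$, with Puiseux series $y_i$. It suffices to work at a general point of $t=0$. After a substitution $t=\tau^l$, all $y_i(\phi^*x)$ are holomorphic there. One of the functions $w=y-y_i$ is then divisible by $\tau^k$ with $k\ge ln/\mu$.

Write $\omega=\alpha\,dx+\beta\,dy$. Since $\alpha(x,y_i)dx+\beta(x,y_i)dy_i=0$, we have
\[
\omega=\bigl(\alpha(x,y)-\alpha(x,y_i)\bigr)dx+\bigl(\beta(x,y)-\beta(x,y_i)\bigr)dy_i+\beta(x,y)\,dw .
\]
Each term lies in $\tau^k\Omega^1(\log\tau)$. The substitution multiplies orders of logarithmic forms by $l$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{web}]
\emph{Step 1. Splitting the web.}
Blow up points $q$ of the strict transform $\widetilde B$ of $B$ at which the reduced total transform $\widetilde\Delta$ of $\Delta$ is singular. Each such blow-up lowers $\widetilde B\cdot\widetilde\Delta$ by at least the multiplicity $m_q\le m$ of $\widetilde B$ at $q$. So the process stops at a surface $Y$, and
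\[
\sum m_q\le de,\qquad \widetilde B\cdot\widetilde\Delta\le de,\qquad \widetilde B^2\ge d^2-mde .
\]
Normalize $Y$ in the splitting field of $\sigma$, which has degree $N\le s!$. Let $Z$ be the minimal resolution of the result. The curve $\widetilde B$ meets $\widetilde\Delta$ only at smooth points of $\widetilde\Delta$. Hence, near $C$, the map $Z\to Y$ has the local form $(u,v)\mapsto(u^n,v)$ with $n\le N$, and $C$ is the pullback of $\widetilde B$. The multiplicities of $C$ are at most $\mu=Nm$.

Let $H$ be the pullback of a line. Write $K_Z=-3H+R$, with $R$ effective and supported in $F$. Near $C$ the ramification divisor of $Z\to Y$ is at most the pullback of $\widetilde\Delta$. Therefore
\begin{equation}\label{numbers}
H\cdot C=Nd,\quad C^2\ge N(d^2-mde),\quad F\cdot C\le Nde,\quad R\cdot C\le2Nde .
\end{equation}

On $Z$ write $\sigma=a_0\prod(\xi-v_j\eta)$, and put $u_j=a_0v_j$ and $\omega_j=u_j\,dx+a_0\,dy$. The $u_j$ are the roots of $t^s+a_1t^{s-1}+a_0a_2t^{s-2}+\dots+a_0^{s-1}a_s$. So they are sections of $\cO(e_0H)$, and $\omega_j$ is a section of $\pi^*\Omega^1_{\PP^2}((e_0+2)H)$. For $i\neq j$ the product $\theta_{ij}=\omega_i\wedge\omega_j$ is a section of $\cO((2e_0+1)H)$ with no zeros outside $F$.

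Exactly one $\omega_j$ restricts to zero on a given component of $C$. This defines the decomposition $C=\sum C_j$. Outside $F$ the $C_j$ are smooth and pairwise transversal.

\smallskip
\emph{Step 2. Self-intersections.} We claim that
\begin{equation}\label{self}
C_j^2\le2\mu e\,H\cdot C_j .
\end{equation}
Take a log resolution of $C_j$, and let $\sum n_EE$ be the total transform of $C_j$. By Lemma \ref{order}, $\omega_j$ gives a non-zero map
\[
\cO\Bigl(\sum\lceil n_E/\mu\rceil E-eH\Bigr)\to\Omega^1\Bigl(\log\sum E\Bigr).
\]
By the Bogomolov--Sommese theorem (cf.\ \cite[Cor.~6.9]{ev}) the source is not big. Hence $C_j-\mu eH$ is not big. If (\ref{self}) failed, this class would have positive square. By the Hodge index theorem it would also have positive intersection with $H$. So it would be big, a contradiction.

\smallskip
\emph{Step 3. Intersections on $F$.} For $i\ne j$ we claim that
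\begin{equation}\label{mutual}
\sum_{z\in F}(C_i\cdot C_j)_z\le2\mu e\,H\cdot C_j .
\end{equation}
Let $\gamma$ be a parametrized branch of $C_j$ at $z\in F$. Lemma \ref{order} gives $(C_i\cdot\gamma)_z\le\mu(\ord\gamma^*\omega_i+1)$. Let $\ell$ be a general local coordinate on $\PP^2$ centred at $\pi(z)$. In the rank two bundle $\pi^*\Omega^1_{\PP^2}$ we have the identity
\[
(\omega_i\wedge\omega_j)\,d\ell+(\omega_j\wedge d\ell)\,\omega_i+(d\ell\wedge\omega_i)\,\omega_j=0 .
\]
As $\gamma^*\omega_j=0$, it gives
\[
\ord\gamma^*\omega_i+1\le\ord\gamma^*\theta_{ij}+\ord\gamma^*\ell\le\ord\gamma^*\theta_{ij}+(\gamma\cdot\pi^*\Delta)_z .
\]
Summing over all $\gamma$ proves (\ref{mutual}).

\smallskip
\emph{Step 4. Resolution along $F$.}
Denote the delta invariant by $\delta_z$. Every component $\Gamma$ of $C$ has $H\cdot\Gamma\ge1$. So adjunction gives $2\sum_z\delta_z(C_j)\le C_j^2+R\cdot C_j$. Together with (\ref{numbers}), (\ref{self}) and (\ref{mutual}) this yields
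\[
\sum_{z\in F}\delta_z(C)=O(mde).
\]

Now blow up, repeatedly, the points $q\in C\cap F$ which are not nodes of $C+F$. Each time replace $C$ by its strict transform and $F$ by its reduced total transform. Let $\mu_q$ and $\nu_q$ be the multiplicities of $C$ and $F$ at $q$. The blow-up lowers $\sum\delta_z(C)$ by $\mu_q(\mu_q-1)/2$ and lowers $C\cdot F$ by $\mu_q(\nu_q-1)$. A blow-up with $\mu_q=\nu_q=1$ is followed by one with $\mu_q=1$ and $\nu_q=2$. So the process stops, and in terms of the initial data
\[
\sum\mu_q^2\le4\sum_{z\in F}\delta_z(C)+2\,C\cdot F=O(mde).
\]

In this process $C^2$ decreases by $\sum\mu_q^2$, the numbers $C_j^2$ do not increase, and $R\cdot C$ increases by $\sum\mu_q$. The first estimate in (\ref{crossings}) now follows from (\ref{numbers}) and (\ref{self}). The second follows from adjunction, since $-\Gamma^2\le2+K_Z\cdot\Gamma\le R\cdot\Gamma$ and $R\cdot\Gamma\ge0$.
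\end{proof}

\section{Boundedness theorem for local systems}\label{main}

\begin{theorem}\label{mainresult}
For $\rho\ge1$ and $\varepsilon>0$ there is a constant $c(\rho,\varepsilon)$ with the following property. Let $V$ be an irreducible local system of rank $\rho$ on $U$, primitive along $B$ and ramified along every component of $B$. Let $\cQ$ be a quotient bundle of $\cV$ with $\deg\cQ\le-\varepsilon d$. Then
\[
\dim W(V,\cQ)\le c(\rho,\varepsilon)\,m .
\]
\end{theorem}

We need two lemmas. The first describes the monodromy at the crossings of leaves.

\begin{lemma}\label{local}
Let $p$ be an ordinary $k$-fold point of $B$ with $T_p^*\PP^2\not\subset\Ch V$. Let $T_1,\dots,T_k$ be the operators on $V$ given by standard meridians of the branches at $p$. Then $(T_j-1)(T_i-1)=0$ for $i\ne j$. In particular, the kernel and the image of each $T_i-1$ are invariant under the local fundamental group.
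\end{lemma}

\begin{proof}
Take a general linear function $\ell$ vanishing at $p$. The vanishing cycles of $IC(V)$ for $\ell$ are zero at $p$ (cf.\ \cite[Prop.~8.6.3]{ks}). So the cohomology of $IC(V)$ on a small ball restricts isomorphically to a disk $\{\ell=t\}$, where $t\ne0$ is small. On this disk $IC(V)$ is $j_*V$, up to shift.

The complement of $B$ in the disk has a free fundamental group with standard generators $\gamma_1,\dots,\gamma_k$. The local fundamental group is the quotient of it in which $\gamma=\gamma_1\cdots\gamma_k$ is central. The group $H^1(j_*V)$ of the disk is represented by the cocycles $u$ with $u(\gamma_l)\in(T_l-1)V$ for all $l$. Hence every such cocycle factors through the local fundamental group. Comparing $u(\gamma_j\gamma)$ with $u(\gamma\gamma_j)$, we get
\[
(T_j-1)u(\gamma)=(T_1\cdots T_k-1)u(\gamma_j).
\]

For $v\in(T_i-1)V$ take $u(\gamma_i)=v$ and $u(\gamma_l)=0$ for $l\ne i$. Then $w=u(\gamma)=T_1\cdots T_{i-1}v$ is fixed by all $T_j$ with $j\ne i$. It follows that $v=w$, which proves the first assertion. For the second, note that $T_j$ is the identity on the image of $T_i-1$, and that $T_j-1$ takes values in the kernel of $T_i-1$.
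\end{proof}

The second lemma shows that an irreducible local system cannot have many such crossings.

\begin{lemma}\label{bg}
Let $E$ be a curve on a smooth projective surface $Z$, and let $V$ be an irreducible local system of rank $\rho$ on $Z\setminus E$. Let $C_1,C_2\subset E$ be smooth curves without common components. For $i=1,2$ let $V_i$ be a local subsystem of $V$ defined on the complement of $E$ in a neighbourhood of $C_i$. Assume that $V_1\subset V_2$ near $C_1\cap C_2$. For a component $\Gamma$ of $C_1$ let $b_\Gamma$ be the rank of $V_1$ near $\Gamma$. For a component $\Gamma$ of $C_2$ let $b_\Gamma$ be the corank of $V_2$ near $\Gamma$. Put $A_i=\sum_{\Gamma\subset C_i}b_\Gamma\Gamma$. Then
\[
2A_1\cdot A_2\le\sum_{\Gamma\subset C_1\cup C_2}b_\Gamma(b_\Gamma-\rho)\,\Gamma^2 .
\]
\end{lemma}

\begin{proof}
Let $\cE$ be a coherent lattice in the regular meromorphic connection on $Z$ attached to $V$. Choose $D$ with $\nabla\cE\subset\cE\otimes\Omega^1(D)$. Near $C_i$ the subsystem $V_i$ defines a meromorphic subconnection (cf.\ \cite{deligne70}). Let $\cE_i$ be its intersection with $\cE$, a saturated analytic subsheaf of $\cE$.

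For an integer $t>0$ define $\cE'_t\subset\cE$ to be $\cE_2+\cE(-tC_2)$ near $C_2$ and $\cE$ elsewhere. Near $C_1$ it contains $\cE_1$ as a saturated subsheaf. Define $\cE''_t$ to be $\cE'_t+\cE_1(tC_1)$ near $C_1$ and $\cE'_t$ elsewhere. These are torsion free coherent sheaves on $Z$, and
\[
\cE/\cE'_t=(\cE/\cE_2)\otimes\cO_{tC_2},\qquad \cE''_t/\cE'_t=\cE_1(tC_1)/\cE_1 .
\]
Filter both quotients by the order along $C_i$ and apply Riemann--Roch on the components. This gives
\[
c_1(\cE''_t)=c_1(\cE)+t(A_1-A_2),\qquad
\chi(\cE''_t)=\frac{t^2}{2}\sum b_\Gamma\Gamma^2+O(t).
\]
By Riemann--Roch on $Z$,
\begin{equation}\label{disc}
c_1(\cE''_t)^2-2\rho\,{\rm ch}_2(\cE''_t)=t^2\Bigl((A_1-A_2)^2-\rho\sum b_\Gamma\Gamma^2\Bigr)+O(t).
\end{equation}

The connection maps $\cE''_t$ to $\cE''_t\otimes\Omega^1(D+C_1+C_2)$. Fix an ample divisor $H$. By Lemma \ref{gap}, the differences between the Harder--Narasimhan slopes $\mu_i$ of $\cE''_t$ are bounded independently of $t$. Apply Bogomolov's inequality \cite[Thm.~3.4.1]{hl} to the graded pieces, of ranks $\rho_i$, and then apply the Hodge index theorem. We find that the left side of (\ref{disc}) is at least $-\sum_{i<j}\rho_i\rho_j(\mu_i-\mu_j)^2/H^2$, which is bounded. So the coefficient of $t^2$ is non-negative. Since $A_i^2=\sum_{\Gamma\subset C_i}b_\Gamma^2\Gamma^2$, this is the assertion.
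\end{proof}

\begin{proof}[Proof of Theorem \ref{mainresult}]
Implied constants now depend on $\rho$ and $\varepsilon$. We may assume that $r=\dim W(V,\cQ)\ge r_0$. Theorem \ref{pde} provides $\sigma$, and we define $e$ and $\Delta$ as in Section \ref{webs}. By (\ref{trivial}), $e=O(d/r)$. If $d\le2e$, then $r=O(1)$. Otherwise the components of $B$ not contained in $\Delta$ form an invariant curve of degree at least $d/2$. Apply Proposition \ref{web} to this curve.

The image $\Pi$ of $\pi_1(Z\setminus(C\cup F))$ in $\pi_1(U)$ is normal of finite index. Let $V'$ be an irreducible subsystem of $\pi^*V$. The map $\pi$ is \'etale at a general point of any component $\Gamma$ of $C$. So a meridian of $\Gamma$ maps to a meridian of $B$ lying in $\Pi$. By primitivity it acts on $V'$ by an operator $T_\Gamma\ne1$. Put $b_\Gamma=\rk(T_\Gamma-1)$, so that $1\le b_\Gamma\le\rk V'$.

At a point of $C\cap F$ the local fundamental group is abelian. At a singular point of $C$ the map $\pi$ is \'etale, $B$ has an ordinary multiple point, and $a_0\ne0$. So Lemma \ref{local} applies there, and its conclusion passes to $V'$. Therefore, for $i\ne j$, the images of the $T_\Gamma-1$ form a local subsystem of $V'$ along all of $C_i$, and the kernels form one along all of $C_j$. The first is contained in the second near $C_i\cap C_j$. By Lemma \ref{bg},
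\[
2\,C_i\cdot C_j\le2A_i\cdot A_j\le\rho^2\sum_\Gamma\max(0,-\Gamma^2).
\]
Now (\ref{crossings}) gives $d^2=O(mde)=O(md^2/r)$, that is, $r=O(m)$.
\end{proof}

\section{Albanese varieties of multiple planes}\label{covers}

Let $\pi:S\to\PP^2$ be a normal Galois cover with group $G$, unramified outside $B$. Let $\widetilde S$ be an equivariant resolution. A representation $V$ of $G$ is a local system on $U$, and we put
\[
h(V)=\dim\bigl(H^1(\widetilde S,\CC)\otimes V\bigr)^G .
\]

\begin{theorem}\label{finite}
If $V$ is irreducible of dimension $\rho$ and primitive along $B$, then $h(V)\le c(\rho)m$. The constant depends neither on $G$ nor on $B$.
\end{theorem}

\begin{proof}
We have $h(V)=0$ for the trivial representation. Otherwise, passing to a quotient of $S$, we may assume that $G$ acts faithfully on $V$ and that $V$ is ramified along every component $B_i$ of $B$.

Let $P'$ be the complement of the singular points of $B$. Then $S'=\pi^{-1}(P')$ is smooth. The exceptional curves of $\widetilde S$ have a negative definite intersection matrix, so $H^1(S',\CC)=H^1(\widetilde S,\CC)$. Also
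\[
H^1(P',j_*V)=(H^1(S',\CC)\otimes V)^G,\qquad \cV=(\pi_*\cO_{S'}\otimes V)^G .
\]
The class of a holomorphic $1$-form maps to zero in $H^1(S',\cO^{an})$. Hence $W(V,\cV)$ contains $(H^{1,0}(\widetilde S)\otimes V)^G$. The dimensions of the latter space for $V$ and for $\overline V$ add up to $h(V)$.

Write the eigenvalues of a meridian of $B_i$ as $\zeta=\exp(2\pi\sqrt{-1}\,\alpha)$ with $0\le\alpha<1$, and put
\[
w(V)=\sum_i\deg B_i\sum_\alpha\min(\alpha,1-\alpha).
\]
Then $w(\overline V)=w(V)\le-\deg\cV$. We have $\min(\alpha,1-\alpha)\ge|1-\zeta|/2\pi$. For $\zeta\ne1$ the norm of $1-\zeta$ is a non-zero integer, so the average of $|1-\zeta|$ over the Galois conjugates is at least $1$. Hence the average of $w$ over the conjugates of $V$ is at least $d/2\pi$.

All conjugates have the same $h$ and are primitive along $B$. So we may replace $V$ by a conjugate with $\deg\cV\le-d/2\pi$ and $\dim W(V,\cV)\ge h(V)/2$. Now apply Theorem \ref{mainresult}.
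\end{proof}

For abelian covers all representations have dimension one. So each factor considered in \cite{libabelian} is controlled by a single constant: every character occurs in $H^1(\widetilde S,\CC)$ at most $c(1)m$ times. For general covers we obtain the following.

\begin{corollary}\label{planes}
Let $X\to\PP^2$ be a finite map of degree $n$ from a normal irreducible surface, with branch curve $B$. Assume one of the following:
\begin{enumerate}
\item $B$ is irreducible;
\item the branching is simple, i.e.\ the meridians act as transpositions;
\item $n\ge5$ and the monodromy group contains the alternating group.
\end{enumerate}
Then the Albanese variety of a resolution of $X$ has dimension at most $c(n)m$. If $X$ is smooth, its dimension is bounded by a constant depending only on $n$.
\end{corollary}

\begin{proof}
Twice the dimension is the sum of $h(V)$ over the irreducible constituents $V$ of the permutation representation. In case (1) they are all primitive along $B$. In cases (2) and (3) the normal closure of a meridian acts doubly transitively. So there is only one non-trivial constituent, and it satisfies condition (b) of Section \ref{prelim}.

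It remains to show that $m\le2n$ if $X$ is smooth. Let $x\in X$ be a point over $p\in B$, with local degree $n_x$. Let $C$ be the preimage of a general line through $p$. The pencil of such preimages has base points of multiplicities $\nu_q$ at and infinitely near $x$, with $\sum\nu_q^2=n_x$. Blowing them up resolves $C$, by Bertini's theorem. So the Milnor number of $C$ at $x$ is at most $\sum\nu_q(\nu_q-1)\le n_x$.

By Teissier's formula \cite[Ch.~II, Prop.~1.2]{teissier}, the intersection number at $x$ of $C$ with the ramification divisor is this Milnor number plus $n_x-1$. It is thus less than $2n_x$. Summing over $x$ and using the projection formula, we get ${\rm mult}_pB<2n$.
\end{proof}

The bound for smooth $X$ also holds for covers of $\PP^k$ with $k>2$, by the Lefschetz theorems applied to the preimage of a general plane.

\begin{example}
The double plane branched along $m=2g+2$ concurrent lines has irregularity $g$. So the linear dependence on $m$ in Theorem \ref{finite} and Corollary \ref{planes} cannot be improved.
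\end{example}

\begin{example}\label{sym}
Let $C$ be a hyperelliptic curve of genus $g$. The smooth surface $\Sym^2C$ has irregularity $g$ and is a cover of degree $4$ of $\Sym^2\PP^1=\PP^2$. The branch curve consists of a conic and $2g+2$ of its tangents, so $m=2$. The monodromy group is dihedral of order $8$, and $H^1$ is accounted for by its two-dimensional representation, which is induced. So primitivity cannot be omitted.
\end{example}

\section{Applications to Mordell--Weil ranks}

Let $A$ be an abelian variety over $K=\CC(x,y)$. By the Lang--N\'eron theorem, the quotient of $A(K)$ by the complex points of the $K/\CC$-trace is finitely generated. Its rank is the \emph{Mordell--Weil rank} of $A$.

\begin{theorem}\label{mw}
Let $A$ have dimension $g$ and good reduction along every curve not contained in $B$. Assume that $B$ is irreducible or that $A$ is geometrically simple. Then the Mordell--Weil rank of $A$ is at most $c(g)m$.
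\end{theorem}

\begin{proof}
The rank is additive and invariant under isogeny, so we may assume that $A$ is simple over $K$. Let $H_\ZZ$ be the local system of the first homology groups of the fibres. Replace $B$ by the union of the components along which $H_\ZZ$ is ramified. If there are none, $A$ is constant and the rank is zero. Otherwise $A$ has trace zero. Put $W=A(K)\otimes\QQ$ and $r=\dim W$.

\smallskip
\emph{Step 1. The local systems.}
The local system $H_\QQ$ is semisimple, and its isotypic components are subvariations of Hodge structure (cf.\ \cite[4.2]{hodge2}). Since $A$ is simple, $H_\QQ$ is isotypic. So the irreducible constituents of $H_\CC$ are conjugate under ${\rm Aut}(\CC)$, and each is ramified along every component of $B$.

If $A$ is geometrically simple, the same argument applies on every finite \'etale cover of $U$. Hence the constituents over a subgroup $\Pi$ of finite index are all conjugate, and an element of $\Pi$ acts trivially on one of them only if it acts trivially on all. In both cases of the theorem, therefore, the constituents of $H_\CC$ are primitive along $B$.

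Write $H_\CC=\bigoplus V_k$, where the $V_k$ are complex subvariations with irreducible local systems (cf.\ \cite[1.13]{finitude}). Let $V$ be one of the $V_k$ or of the $\overline{V_k}$, regarded as a quotient of $H_\CC$. Put $\cQ_V=\cV/F^0\cV$, where $F^0\cV$ is the saturated extension of the Hodge filtration. We shrink $P'$ so that these sheaves are locally free. Define $\cQ_H$ in the same way for $H_\CC$. It extends the bundle of Lie algebras of $A$.

\smallskip
\emph{Step 2. Classes of sections.}
Near a general point of $B$, the variety $A$ acquires semi-abelian reduction on a cyclic cover. The Lie algebra of the semi-abelian model is the canonical extension of the homology modulo $F^0$ (cf.\ \cite[Ch.~VI]{fc}). Its invariants under the cyclic group form $\cQ_H$. A multiple of a given point of $A(K)$ extends to a section of this model, and so has a holomorphic logarithm. Averaging over the cyclic group changes the logarithm by a section of $H_\QQ$ and produces a section of $\cQ_H$.

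After shrinking $P'$ again, every element of $W$ thus has local logarithms in $\cQ_H$, which differ by sections of $j_*H_\QQ$. This gives a map
\[
W\to\ker\bigl(H^1(P',j_*H_\QQ)\to H^1(P',\cQ_H^{an})\bigr).
\]
It is injective. Indeed, a point with trivial class in $H^1(U,H_\ZZ)$ is infinitely divisible, hence zero by the Lang--N\'eron theorem.

Let $r(V)$ be the dimension of the image of $W\otimes\CC$ in $H^1(P',j_*V)$. Then
\begin{equation}\label{ranks}
r(V)\le\dim W(V,\cQ_V),\qquad r(\overline V)=r(V),\qquad \sum_kr(V_k)\ge r .
\end{equation}
By Theorem \ref{mainresult}, it suffices to find $V$ with $r(V)\ge r/2g$ and $\deg\cQ_V\le-\varepsilon(g)d$.

\smallskip
\emph{Step 3. Degrees.}
Restrict to a general line $\ell$. Take a Galois cover $\ell'\to\ell$ over which $A$ has semi-abelian reduction. Let $\cQ'_V$ be the analogue of $\cQ_V$ on $\ell'$. Its dual is a direct summand of the Hodge bundle, which is nef. So $\lambda(V)=-\deg\cQ'_V/\deg(\ell'/\ell)$ is non-negative. The sum $\lambda=\sum\lambda(V_k)$ is the stable height of $A$ over $\ell$. Since $\cQ_V|_\ell$ is the invariant direct image of $\cQ'_V$,
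\begin{equation}\label{degree}
-\deg\cQ_V=\lambda(V)+\sum\alpha .
\end{equation}
Here $\alpha\in[0,1)$ runs through those exponents of $V$, at the $d$ points of $B\cap\ell$, which occur on the quotient $\cQ'_V$. There are two cases.

Suppose first that the monodromy of $H_\ZZ$ is not unipotent at $d/2$ or more of these points. At each such point every $V_k$ has an exponent $\alpha\ne0$. It is a rational number with denominator at most some $n(g)$, because the monodromy is integral of size $2g$ and quasi-unipotent. The polarization identifies $\cQ'_{\overline V}$ with the dual of the $F^0$ part of $V$. So either $\alpha$ occurs in (\ref{degree}) for $V_k$, or $1-\alpha$ occurs in it for $\overline{V_k}$. Choose $k$ with $r(V_k)\ge r/2g$. Then one of $V_k,\overline{V_k}$ has $\deg\cQ_V\le-d/4n(g)$, and we are done by (\ref{ranks}).

Suppose now that the monodromy is unipotent, and hence of infinite order, at $d/2$ or more points. Then no $V_k$ is unitary, so each has both Hodge types. A non-zero map between two of the $V_k$ shifts the Hodge types by a constant, which must therefore be zero. Hence $\End(H_\QQ)$ has type $(0,0)$ and equals $\End_K(A)\otimes\QQ$ (cf.\ \cite[4.4.3]{hodge2}). So $W$ is a module over $\End(H_\QQ)$, and isomorphic $V_k$ have the same $r(V_k)$. Since $W$ is defined over $\QQ$, the same is true for conjugate $V_k$. Thus $r(V_k)\ge r/2g$ for all $k$.

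By Zarhin's trick $(A\times A^\vee)^4$ is principally polarized. It gives a map from $\ell$ to the Satake compactification of the moduli space in dimension $8g$. The ample Hodge class $\omega$ has degree $8\lambda$ on $\ell$ (cf.\ \cite[Ch.~V, \S2]{fc}). At least $d/2$ points of $\ell$ go to the boundary. For some $n'=n'(g)$, the power $\omega^{n'}$ is a line bundle and its product with the ideal of the boundary is globally generated. So it has a section which vanishes on the boundary but not on all of $\ell$. Hence $d/2\le8n'\lambda$. Some $V_k$ has $\lambda(V_k)\ge\lambda/2g$, and (\ref{degree}) gives $\deg\cQ_{V_k}\le-d/32gn'$.
\end{proof}

\begin{corollary}
There is an absolute constant $c$ such that every elliptic curve over $\CC(x,y)$ has Mordell--Weil rank at most $cm$, where $m$ is the largest multiplicity of a point on its reduced discriminant curve in $\PP^2$.
\end{corollary}

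In particular, the ranks bounded linearly in the degree in \cite{coglib} and \cite{kloosterman} are bounded by a constant.

\begin{remark}
Let $E$ be a non-constant elliptic curve over $\CC(t)$. Extend scalars to $\CC(t,t')$ and take the Weil restriction to the field of symmetric functions. The result is an abelian surface over $\CC(x,y)$ with the same rank as $E$. As in Example \ref{sym}, it has good reduction outside a conic and finitely many of its tangents, so that $m=2$. Thus Theorem \ref{mw} for all abelian surfaces would imply that ranks of elliptic curves over $\CC(t)$ are bounded. This remains open. The largest known rank is $76$ (cf.\ \cite{leezhang}).
\end{remark}

\begin{thebibliography}{99}

\bibitem{acl} E. Artal Bartolo, J. I. Cogolludo-Agust\'in, A. Libgober, \emph{Albanese varieties of cyclic covers of the projective plane and orbifold pencils}, Nagoya Math. J. 227 (2017), 189--213.

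\bibitem{cln} D. Cerveau, A. Lins Neto, \emph{Holomorphic foliations in $\CC P(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier 41 (1991), 883--903.

\bibitem{chud} D. V. Chudnovsky, G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. 1135, Springer, 1985, 9--51.

\bibitem{cilmir} C. Ciliberto, R. Miranda, \emph{Non-cyclic triple planes with branch curve of degree at most 10}, arXiv:2512.07965.

\bibitem{coglib} J. I. Cogolludo-Agust\'in, A. Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. 697 (2014), 15--55.

\bibitem{deligne70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{hodge2} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

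\bibitem{finitude} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{ev} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem{fpv} D. Faenzi, F. Polizzi, J. Vall\`es, \emph{Triple planes with $p_g=q=0$}, arXiv:1605.02102.

\bibitem{flp} M. Falla Luza, J. V. Pereira, \emph{Extactic divisors for webs and lines on projective surfaces}, arXiv:1509.05435.

\bibitem{fc} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{gmpsw} A. Grassi, R. Miranda, K. Paranjape, V. Srinivas, T. Weigand, \emph{Bounds on the Mordell--Weil rank of elliptic fibrations}, arXiv:2603.24666.

\bibitem{htt} R. Hotta, K. Takeuchi, T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

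\bibitem{hl} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{ks} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{kloosterman} R. Kloosterman, \emph{Cuspidal plane curves, syzygies and a bound on the MW-rank}, J. Algebra 375 (2013), 216--234.

\bibitem{lazarsfeld} R. Lazarsfeld, \emph{A Barth-type theorem for branched coverings of projective space}, Math. Ann. 249 (1980), 153--162.

\bibitem{leezhang} K.-H. Lee, Y. Zhang, \emph{An elliptic curve over $\CC(t)$ of Mordell--Weil rank 76}, arXiv:2612.49086.

\bibitem{libcyclic} A. Libgober, \emph{On Mordell--Weil groups of isotrivial abelian varieties over function fields}, Math. Ann. 357 (2013), 605--629.

\bibitem{libabelian} A. Libgober, \emph{Albanese varieties of abelian covers}, arXiv:1401.5008.

\bibitem{mochizuki} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles II}, arXiv:math/0602266.

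\bibitem{teissier} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973), 285--362.

\bibitem{zariski} O. Zariski, \emph{On the irregularity of cyclic multiple planes}, Ann. of Math. 32 (1931), 485--511.

\end{thebibliography}

\end{document}
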